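\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\data}{\texttt{data}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{The singular set in quasiconvex multi-phase variational problems}
\author{Claude}
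\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that vector-valued minimizers of strongly quasiconvex integrals with controlled multi-phase growth $|Dw|^p+a(x)|Dw|^q+b(x)|Dw|^s$ have a fractionally differentiable gradient, and that their singular set has Hausdorff dimension strictly less than the dimension $n$ of the domain. No Lipschitz bound is assumed, and standard $p$-growth is included. Conversely, for $n\ge2$ and a fixed target dimension, every $d\in(0,n)$ is the dimension of the singular set of a Lipschitz minimizer of a smooth, autonomous, strongly polyconvex integral with bounded second derivatives.
\end{abstract}

\section{Introduction and results}
This paper concerns the size of the set where a minimizer of
\begin{equation}\label{fun}
w\mapsto\int_\Omega F(x,w,Dw)\,dx,\qquad w\colon\Omega\to\R^N,
\end{equation}
can fail to be regular. Here $\Omega\subset\R^n$ is open and bounded, and $n\ge2$. We write $\Sing u$ for the complement in $\Omega$ of the largest open set on which $u$ is of class $C^1$.

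For scalar problems one expects $\Sing u=\emptyset$, provided the dependence on $x$ is balanced against the growth in the gradient. For double phase energies this was proved by Colombo and Mingione \cite{CM} and Baroni, Colombo and Mingione \cite{BCM}; see \cite{HO} for a recent improvement when $p>n$, and \cite{FMM,BDS} for counterexamples when the balance fails. De Filippis and Oh \cite{DO} proved it for the multi-phase integrand $H(x,|Dw|)$, where
\begin{equation}\label{H}
H(x,t):=t^p+a(x)t^q+b(x)t^s,\qquad 1<p<q<s,
\end{equation}
under the conditions
\begin{equation}\label{rat}
0\le a\in C^{0,\alpha}(\Omega),\quad 0\le b\in C^{0,\beta}(\Omega),\quad \alpha,\beta\in(0,1],\quad
\frac qp\le1+\frac\alpha n,\quad \frac sp\le1+\frac\beta n.
\end{equation}

For vector-valued maps and integrands without special structure, singularities appear even in smooth uniformly convex problems \cite{Ne,SY,MoS}. Moreover, the natural hypothesis is then quasiconvexity rather than convexity. Evans \cite{Ev} proved that strong quasiconvexity implies $|\Sing u|=0$. His theorem has been extended in many directions \cite{AF2,GM,CFM}, including $(p,q)$-growth \cite{DF,GK} and double phase growth \cite{JO}.

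The basic question left by these results is whether $\Sing u$ is smaller than a general null set; see the survey \cite{Dark}. For smooth uniformly convex integrands $F(z)$ with bounded second derivatives, difference quotients show that $\Sing u$ has Hausdorff dimension at most $n-2$, and is empty if $n=2$. Mingione \cite{Mi} and Kristensen and Mingione \cite{KM1} obtained dimension bounds for monotone systems and convex integrals with H\"older coefficients. These methods need convexity. In the quasiconvex case the Euler--Lagrange system alone gives no such information, since it can have Lipschitz solutions that are nowhere $C^1$ \cite{MS,Sz}.

The closest earlier result that we know of is due to Kristensen and Mingione \cite{KM2}. If a minimizer of a strongly quasiconvex integral is \emph{assumed to be Lipschitz}, then its singular set is uniformly porous. It therefore has dimension less than $n$, with a bound depending on the Lipschitz constant. Minimizers need not be Lipschitz \cite{SY}. This leaves two questions. Is the dimension less than $n$ for all minimizers? Is there a universal bound, like $n-2$ in the convex case? We show that the answers are yes and no, respectively.

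We work with multi-phase growth. We assume that $F$, $\partial_zF$ and $\partial_{zz}F$ are continuous on $\Omega\times\R^N\times\R^{N\times n}$ and that
\begin{equation}\label{ass}
\left\{\begin{aligned}
&\nu H(x,|z|)\le F(x,v,z)\le L\,H(x,1+|z|),\\
&|\partial_{zz}F(x,v,z)|\le L\,\frac{H(x,1+|z|)}{(1+|z|)^2},\\
&\int_{\R^n}\big[F(x,v,z+D\varphi(y))-F(x,v,z)\big]\,dy\ge\nu\int_{\R^n}\frac{H(x,1+|z|+|D\varphi|)}{(1+|z|+|D\varphi|)^2}\,|D\varphi|^2\,dy,\\
&|F(x,v,z)-F(x',v',z)|\le L_1\big(|x-x'|+|v-v'|\big)^\gamma(1+|z|)^s
\end{aligned}\right.
\end{equation}
for all values of the variables and all $\varphi\in C_c^\infty(\R^n,\R^N)$. Here $\nu,L,L_1>0$ and $0<\gamma\le\min\{\alpha,\beta\}$. A model is $F_p(z)+a(x)F_q(z)+b(x)F_s(z)$, where each $F_t$ is strongly quasiconvex with $t$-growth. The choice $a\equiv b\equiv0$ gives standard $p$-growth. We put $\data:=(n,N,p,q,s,\nu,L,\gamma)$.

\begin{theorem}[Dimension of the singular set]\label{T1}
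Let $u$ be a local minimizer of \eqref{fun} under assumptions \eqref{H}--\eqref{ass}. There are $\sigma,\vartheta\in(0,1)$, depending only on $\data$, such that $u\in C^{1,\vartheta}_{\loc}(\Omega\setminus\Sing u)$ and
\[
\dim_{\mathcal H}(\Sing u)\le n-2\sigma .
\]
\end{theorem}

No bound smaller than $n$ can depend on the dimensions and exponents alone. This is so even for smooth autonomous integrands and Lipschitz minimizers.

\begin{theorem}[Singular sets of any dimension]\label{T2}
Let $n\ge2$, $N\ge90n+72$ and $d\in(0,n)$. There are $F\in C^\infty(\R^{N\times n})$, a Lipschitz map $u\colon(-1,1)^n\to\R^N$ and a compact set $\Sigma\subset(-1,1)^n$ such that:
\begin{itemize}
\item[(i)] $\partial_{zz}F$ is bounded, $F(z)\approx1+|z|^2$, and $F(z)-\frac12|z|^2$ is polyconvex;
\item[(ii)] $F(Du)=\min F$ almost everywhere, so that $u$ minimizes $\int F(Dw)\,dx$;
\item[(iii)] $u$ is smooth outside $\Sigma$, $\Sing u=\Sigma$ and $\dim_{\mathcal H}\Sigma=d$.
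\end{itemize}
Moreover, for every $H$ as in \eqref{H}--\eqref{rat} with $p\ge2$, the same map minimizes a functional satisfying \eqref{ass}.
\end{theorem}

In particular, everywhere regularity in the plane fails for strongly quasiconvex integrals. The main step towards Theorem \ref{T1} is a higher differentiability result, which is of independent interest. Let $V(z):=(1+|z|^2)^{(p-2)/4}z$.

\begin{theorem}[Fractional differentiability]\label{T3}
Under the assumptions of Theorem \ref{T1}, $V(Du)\in W^{\sigma,2}_{\loc}(\Omega)$ for some $\sigma=\sigma(\data)\in(0,1)$.
\end{theorem}

By the argument at the end of Section \ref{S5}, the gradient of the map in Theorem \ref{T2} is not in $W^{\sigma,2}_{\loc}$ when $2\sigma>n-d$. So $\sigma$ can be arbitrarily small, and minimizers need not have second derivatives in $L^2$. Two limitations should be noted. Like \cite{Ev}, and unlike \cite{AF2}, we assume an upper bound on $\partial_{zz}F$. Also, Theorem \ref{T2} says nothing about small target dimensions such as $N=2$.

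We now outline the proofs. Kristensen and Mingione \cite{KM2} combine Evans' Caccioppoli inequality with a square function estimate of Dorronsoro \cite{Do}. We start from the same inequality, but measure the oscillation of $Du$ by the gap in Jensen's inequality, which splits exactly when a cube is subdivided. The Caccioppoli inequality then bounds the gap at small scales by the amount lost in the subdivision. Widman's hole-filling \cite{Wi}, performed in the scale variable, gives geometric decay on average. A similar use of an additivity defect appears in quantitative homogenization \cite{AS}. The three phases are frozen simultaneously by a Lipschitz truncation \cite{AF1} at a low level, so no alternatives between phases are needed.

For Theorem \ref{T2} we build a self-similar map whose gradient lies in a compact set on which the $2\times2$ minors control the variance of every probability measure. We then construct an integrand that is minimal on the range of the gradient. The use of minors to exclude oscillations comes from compensated compactness, see for instance \cite{Sv}. The way we keep different branches of the construction apart imitates the embedding of a solenoid \cite{Wil}.

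\section{Notation and preliminaries}
In Sections 2--5, $c$ denotes a constant depending only on $\data$, while $C$ may also depend on $L_1$ and on the H\"older norms of $a$ and $b$. Further dependencies are shown by subscripts. The open cube with center $x$, side $r$ and edges parallel to the axes is $Q(x,r)$, and $\theta Q(x,r):=Q(x,\theta r)$. We write $(f)_E=\fint_Ef\,dx$.

\begin{definition}
A map $u\in W^{1,1}_{\loc}(\Omega,\R^N)$ is a local minimizer of \eqref{fun} if $H(\cdot,|Du|)\in L^1_{\loc}(\Omega)$ and
\[
\int_{\supp\varphi}F(x,u,Du)\,dx\le\int_{\supp\varphi}F(x,u+\varphi,Du+D\varphi)\,dx
\]
for every $\varphi\in W^{1,1}(\Omega,\R^N)$ with compact support in $\Omega$.
\end{definition}

A function on $\R^{N\times n}$ is polyconvex if it is a convex function of the minors. For real-valued functions, this is equivalent to Jensen's inequality for all finitely supported probability measures that commute with the minors. Polyconvex functions are quasiconvex and separately convex. For these facts see \cite[Chapter 5]{Da}.

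Given $a_0,b_0\ge0$ and $A\in\R^{N\times n}$, put
\[
H_0(t):=t^p+a_0t^q+b_0t^s,\qquad f_0(z):=H_0\big(\sqrt{1+|z|^2}\big),\qquad
\Phi_A(t):=\frac{H_0(1+|A|+t)}{(1+|A|+t)^2}\,t^2 .
\]
For $e>1$ and $m>0$, the second derivative of $t\mapsto(m+t)^{e-2}t^2$ is $(m+t)^{e-4}[2m^2+4(e-1)mt+e(e-1)t^2]$. Hence $\Phi_A$ is convex. Also
\begin{equation}\label{dbl}
\Phi_A(Kt)\le K^{s+1}\Phi_A(t)\qquad\text{for }K\ge1.
\end{equation}
We shall use the elementary equivalences, valid for $e>1$,
\begin{equation}\label{elem}
\int_0^1(1-\tau)(1+|A+\tau\zeta|)^{e-2}d\tau\approx\int_0^1(1+|A+\tau\zeta|)^{e-2}d\tau\approx(1+|A|+|\zeta|)^{e-2}.
\end{equation}
Together with Taylor's formula they give
\begin{equation}\label{breg}
f_0(z)-f_0(A)-\partial f_0(A)\cdot(z-A)\approx\Phi_A(|z-A|)\ge c^{-1}|V(z)-V(A)|^2,
\end{equation}
with constants independent of $a_0$, $b_0$ and $A$.

We need the usual iteration lemma \cite[Lemma 6.1]{Gi} and the multi-phase Sobolev--Poincar\'e inequality \cite[Lemma 1]{DO}, the latter applied componentwise.

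\begin{lemma}\label{iter}
Let $h\ge0$ be bounded on $[r/2,r]$, and let $\theta\in(0,1)$, $B\ge0$, $e>0$. If $h(t)\le\theta h(t')+B\,(r/(t'-t))^e$ for $r/2\le t<t'\le r$, then $h(r/2)\le c_{\theta,e}B$.
\end{lemma}

\begin{lemma}\label{SP}
Assume \eqref{H}--\eqref{rat}. There is $d_0=d_0(n,p,q,s)\in(0,1)$ such that, for every ball $B\subset\Omega$ of radius $r\le1$ and every $w\in W^{1,1}(B,\R^N)$ with $H(\cdot,|Dw|)\in L^1(B)$,
\begin{multline*}
\fint_BH\Big(x,\frac{|w-(w)_B|}r\Big)dx\\
\le c\Big(1+[a]_{0,\alpha}\|Dw\|_{L^p(B)}^{q-p}+[b]_{0,\beta}\|Dw\|_{L^p(B)}^{s-p}\Big)\Big(\fint_BH(x,|Dw|)^{d_0}dx\Big)^{1/d_0}.
\end{multline*}
\end{lemma}

The next inequality says that, up to a small error, the oscillation of a map is controlled by the averages of its gradient on a fine grid.

\begin{lemma}[Two-scale Poincar\'e inequality]\label{two}
Let $\Phi\colon[0,\infty)\to[0,\infty)$ be convex, with $\Phi(0)=0$ and $\Phi(2t)\le2^{s+1}\Phi(t)$. Divide a cube $Q$ of side $r$ into $k^n$ congruent cubes $Q_i$. Then every Lipschitz map $w\colon Q\to\R^N$ with $(w)_Q=0$ satisfies
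\[
\fint_Q\Phi\Big(\frac{|w|}r\Big)dx\le\frac c{k^n}\sum_i\Phi\big(|(Dw)_{Q_i}|\big)+\frac ck\fint_Q\Phi(|Dw|)\,dx .
\]
\end{lemma}

\begin{proof}
We may take $Q=(0,1)^n$. Fix a direction $l$. The cubes $Q_i$ form $k^{n-1}$ rows parallel to $e_l$. On each row, let $w_l(x_l)$ be the average of $w$ over the cross-section at height $x_l$. Let $\tilde w_l$ be the piecewise affine interpolation of $w_l$ at the points $j/k$. Then $\partial_l\tilde w_l=(\partial_lw)_{Q_i}$ on $Q_i$.

We apply Poincar\'e's inequality to $w-w_l$ on cross-sections, and to $w_l-\tilde w_l$ on intervals of length $1/k$. With Jensen's inequality this gives
\[
\int_Q\Phi(|w-\tilde w_l|)\,dx\le c\int_Q\Phi(|Dw|/k)\,dx\le\frac ck\int_Q\Phi(|Dw|)\,dx .
\]
Let $T_l$ denote averaging over $x_l\in(0,1)$. The one-dimensional Poincar\'e inequality gives
\[
\int_Q\Phi(|\tilde w_l-T_l\tilde w_l|)\,dx\le k^{-n}\sum_i\Phi\big(|(Dw)_{Q_i}|\big).
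\]
The operators $T_l$ do not increase $\int_Q\Phi(|\cdot|)$. So the asserted bound holds with $w-T_lw$ on the left-hand side. It remains to write $w=\sum_lT_1\cdots T_{l-1}(w-T_lw)$.
\end{proof}

\section{First regularity results}
In Sections 3--5, $u$ is a local minimizer as in Theorem \ref{T1}, and $\hh(x):=H(x,1+|Du(x)|)\ge1$. All assertions are local. We therefore work in a ball $B_*\Subset\Omega$ of diameter at most one, so small that
\begin{equation}\label{small}
[a]_{0,\alpha}\|Du\|_{L^p(B_*)}^{q-p}+[b]_{0,\beta}\|Du\|_{L^p(B_*)}^{s-p}\le1 .
\end{equation}

\begin{lemma}[Higher integrability]\label{geh}
There is $\delta=\delta(\data)\in(0,1)$ such that, for every cube $Q\subset B_*$,
\[
\Big(\fint_{\frac12Q}\hh^{1+\delta}dx\Big)^{1/(1+\delta)}\le C\Big(1+\fint_Q|Du|^p\,dx\Big)^{s/p}.
\]
\end{lemma}

\begin{proof}
We argue as in \cite[Section 3]{DO}. Let $B_{2r}\subset B_*$, and compare $u$ with $u-\eta(u-(u)_{B_{2r}})$ for cut-off functions $\eta$. By $\eqref{ass}_1$, hole-filling and Lemma \ref{iter},
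\begin{equation}\label{cac0}
\fint_{B_r}H(x,|Du|)\,dx\le c\fint_{B_{2r}}H\Big(x,\frac{|u-(u)_{B_{2r}}|}r\Big)dx+C .
\end{equation}
Lemma \ref{SP} and \eqref{small} turn this into a reverse H\"older inequality whose multiplicative constant depends only on $\data$. Gehring's lemma \cite[Chapter 6]{Gi} then gives $(\fint_{B_r}\hh^{1+\delta})^{1/(1+\delta)}\le C\fint_{B_{2r}}\hh$. Since $s\le p+p/n$, the classical Sobolev--Poincar\'e inequality bounds the right-hand side of \eqref{cac0} by $C(1+\fint_{B_{2r}}|Du|^p)^{s/p}$. Covering $\frac12Q$ by small balls concludes the proof.
\end{proof}

We cannot simply freeze the coefficients, because $H(x_0,|Du|)$ need not be integrable. We truncate $u$ first. Fix a cube $Q_0=Q(x_0,R)\subset B_*$ and set
\[
\lambda:=R^{-\gamma/(2s+2)},\qquad\kappa:=\frac{\delta\gamma}{2s+2},\qquad O:=\{x\in Q_0:\mathcal M(|Du|)(x)>\lambda\}.
\]
Here $\mathcal M$ is the maximal operator over the subcubes of $Q_0$ containing the given point. At Lebesgue points we have $|u(x)-u(y)|\le c|x-y|\,(\mathcal M(|Du|)(x)+\mathcal M(|Du|)(y))$. By Lipschitz extension there is a map $v$ with
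\[
\|Dv\|_{L^\infty(Q_0)}\le c\lambda,\qquad v=u\ \text{ and }\ Dv=Du\quad\text{a.e. in }Q_0\setminus O.
\]
We put $F_0(z):=F(x_0,v(x_0),z)$ and $H_0:=H(x_0,\cdot)$, and define $f_0$ and $\Phi_A$ with this $H_0$. All errors will be measured by
\[
g:=R^{\gamma/2}+\mathbf 1_O\big(\hh+H(\cdot,\lambda)+H_0(\lambda)\big).
\]
Since $\lambda^{s+1}=R^{-\gamma/2}$ and $\gamma\le\min\{\alpha,\beta\}$, we have
\begin{equation}\label{HH}
|H(x,t)-H_0(t)|\le CK^sR^{\gamma/2}\qquad\text{for }x\in Q_0,\ K\ge1,\ 0\le t\le K\lambda .
\end{equation}

\begin{lemma}[Freezing]\label{freeze}
We have
\begin{equation}\label{gsmall}
\int_{Q_0}g\,dx\le CR^\kappa\int_{Q_0}\hh^{1+\delta}dx .
\end{equation}
Moreover, let $Q\subset Q_0$ be a cube, $K\ge1$, and $\varphi\in W_0^{1,\infty}(Q,\R^N)$ with $|D\varphi|\le K\lambda$. Then
\begin{equation}\label{almost}
\int_QF_0(Dv)\,dx\le\int_QF_0(Dv+D\varphi)\,dx+CK^{s+1}\int_Qg\,dx .
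\end{equation}
\end{lemma}

\begin{proof}
Let $x\in Q\subset Q_0$, where $Q$ has side $r$, and let $t=(|Du|)_Q\le r^{-n/p}\|Du\|_{L^p(B_*)}$. By \eqref{rat} and \eqref{small},
\[
\big(a(x)-\inf_Qa\big)t^q+\big(b(x)-\inf_Qb\big)t^s\le ct^p .
\]
Jensen's inequality now gives $H(x,t)\le c(\hh)_Q$. Thus $\lambda\le H(\cdot,\lambda)\le c\mathcal M\hh$ on $O$. With \eqref{HH} we obtain
\[
g\le CR^{\gamma/2}+c\lambda^{-\delta}(\mathcal M\hh)^{1+\delta},
\]
and \eqref{gsmall} follows from the maximal theorem.

Outside $O$, assumption $\eqref{ass}_4$ gives
\[
|F(x,u+\varphi,Du+D\varphi)-F_0(Dv+D\varphi)|\le C(K\lambda R)^\gamma(K\lambda)^s\le CK^{s+1}R^{\gamma/2}.
\]
On $O$, both terms on the left lie between $0$ and $cK^sg$, by $\eqref{ass}_1$. The same bounds hold with $\varphi=0$. Hence \eqref{almost} follows from the minimality of $u$.
\end{proof}

The following is Evans' inequality \cite{Ev}, with an error term. It is essential that $c$ does not depend on $A$.

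\begin{lemma}[Caccioppoli inequality]\label{cacc}
Let $Q\subset Q_0$ be a cube of side $r$, and let $A=(Dv)_Q$. Let $\ell$ be the affine map with $D\ell=A$ and $(\ell)_Q=(v)_Q$. Then
\[
\fint_{\frac12Q}\Phi_A(|Dv-A|)\,dx\le c\fint_Q\Phi_A\Big(\frac{|v-\ell|}r\Big)dx+C\fint_Qg\,dx .
\]
\end{lemma}

\begin{proof}
Put $w=v-\ell$ and $G(\zeta)=F_0(A+\zeta)-F_0(A)-\partial F_0(A)\cdot\zeta$. By $\eqref{ass}_2$ and \eqref{elem},
\begin{equation}\label{G}
|G(\zeta)|+|\zeta||\partial G(\zeta)|\le c\,\Phi_A(|\zeta|).
\end{equation}
Let $r/2\le t<t'\le r$ and $K=r/(t'-t)$. Let $Q_t\subset Q_{t'}$ be the cubes concentric with $Q$ having these sides. Take $\eta\in C_c^\infty(Q_{t'},[0,1])$ with $\eta=1$ on $Q_t$ and $|D\eta|\le cK/r$. Then $|D(\eta w)|\le cK\lambda$.

By approximation, $\eqref{ass}_3$ holds for compactly supported Lipschitz maps. We apply it to $\eta w$, and then use \eqref{almost} with $\varphi=-\eta w$:
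\begin{align*}
\nu\int_{Q_t}\Phi_A(|Dw|)\,dx&\le\int_{Q_{t'}}G(D(\eta w))\,dx\\
&\le\int_{Q_{t'}}\big[G(D(\eta w))-G(Dw)+G(D((1-\eta)w))\big]dx+CK^{s+1}\int_Qg\,dx .
\end{align*}
The bracket vanishes on $Q_t$. Elsewhere it is at most $c\Phi_A(|Dw|)+cK^{s+1}\Phi_A(|w|/r)$, by \eqref{G} and \eqref{dbl}. Filling the hole and applying Lemma \ref{iter} proves the claim.
\end{proof}

\section{Decay on average and Theorem \ref{T3}}
We keep $Q_0=Q(x_0,R)$, $v$ and $g$ as above. For a cube $Q\subset Q_0$ we define the Jensen gap
\[
J(Q):=\fint_Qf_0(Dv)\,dx-f_0\big((Dv)_Q\big).
\]
Averaging \eqref{breg} and using the convexity of $f_0$, we find
\begin{equation}\label{J}
J(Q)\le c\fint_Q\Phi_A(|Dv-A|)\,dx\quad\text{for all }A,\qquad
J(Q)\approx\fint_Q\Phi_{(Dv)_Q}\big(|Dv-(Dv)_Q|\big)dx .
\end{equation}

\emph{Step 1: one subdivision.} Let $k$ be a multiple of $4$, and divide $Q$ into $k^n$ congruent cubes $Q_i$. Up to a null set, $\frac12Q$ is a union of some of them. Let $J_{\rm all}$ be the arithmetic mean of all the numbers $J(Q_i)$, and $J_{\rm in}$ the mean of those with $Q_i\subset\frac12Q$.

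Put $A=(Dv)_Q$ and $A_i=(Dv)_{Q_i}$. Since $A$ is the mean of the $A_i$, \eqref{breg} gives
\begin{equation}\label{split}
J(Q)-J_{\rm all}=k^{-n}\sum_if_0(A_i)-f_0(A)\approx k^{-n}\sum_i\Phi_A(|A_i-A|).
\end{equation}
The same identity on $\frac12Q$ shows that $J_{\rm in}\le J(\frac12Q)$. We now apply in turn \eqref{J}, Lemma \ref{cacc}, Lemma \ref{two} with $w=v-\ell$, and \eqref{split}. The result is
\[
J_{\rm in}\le c_0\big(J(Q)-J_{\rm all}\big)+\frac{c_0}kJ(Q)+C(g)_Q,
\]
where $c_0=c_0(\data)$ does not depend on $k$. We fix $k\ge2c_0$ and obtain
\begin{equation}\label{hole}
J_{\rm in}+c_0J_{\rm all}\le\big(c_0+\tfrac12\big)J(Q)+C(g)_Q .
\end{equation}

\emph{Step 2: averaging over translations and iteration.} Put $r_j=k^{-j}R/8$, $R_0=3R/4$ and $R_{j+1}=R_j-r_j$. Then $R_j\ge R/2$ for all $j$. Define
\[
I_j:=\int_{Q(x_0,R_j)}J(Q(x,r_j))\,dx .
\]
We integrate \eqref{hole}, with $Q=Q(x,r_j)$, over $x\in Q(x_0,R_j)$. Each subcube has the form $Q(x+y_i,r_{j+1})$, where $y_i$ does not depend on $x$, and $Q(x_0+y_i,R_j)\supset Q(x_0,R_{j+1})$. So the integrals of $J_{\rm in}$ and of $J_{\rm all}$ are both at least $I_{j+1}$. Therefore
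\[
I_{j+1}\le\tau I_j+C\int_{Q_0}g\,dx,\qquad\tau:=\frac{c_0+1/2}{c_0+1}<1 .
\]
By \eqref{HH}, $I_0\le\int_{Q_0}f_0(Dv)\,dx\le C\int_{Q_0}(\hh+g)\,dx$. Iterating and using \eqref{gsmall}, we arrive at
\begin{equation}\label{decay}
I_j\le C(\tau^j+R^\kappa)\int_{Q_0}\hh^{1+\delta}dx .
\end{equation}

\emph{Step 3: finite differences.} Let $h\in\R^n\setminus\{0\}$ be small, and choose $R=|h|^{1/2}$. Let $j$ be the largest index with $r_j\ge2|h|$. Then $\tau^j\le cR^{\sigma_0}$, where $\sigma_0=\log(1/\tau)/\log k$.

For $y\in\frac14Q_0$, the set of $x$ such that $Q(x,r_j)$ contains both $y$ and $y+h$ has measure at least $(r_j/2)^n$. This set lies in $\frac12Q_0$. By \eqref{breg}, \eqref{J} and Fubini's theorem,
\[
\int_{\frac14Q_0}|V(Dv(y+h))-V(Dv(y))|^2dy\le cI_j .
\]
We also have $|V(Du)-V(Dv)|^2\le cg$ on $Q_0$. With $\sigma_1=\frac14\min\{\sigma_0,\kappa\}$, estimates \eqref{gsmall} and \eqref{decay} give
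\[
\int_{\frac14Q_0}|V(Du(y+h))-V(Du(y))|^2dy\le C|h|^{2\sigma_1}\int_{Q_0}\hh^{1+\delta}dx .
\]
This inequality no longer involves $v$. Let $B'\Subset B''\Subset B_*$. For small $h$ we cover $B'$ by a grid of cubes $\frac14Q_0$ such that the cubes $Q_0$ lie in $B''$. They have bounded overlap, so
\[
\int_{B'}|V(Du(y+h))-V(Du(y))|^2dy\le C|h|^{2\sigma_1}\int_{B''}\hh^{1+\delta}dx .
\]
The last integral is finite by Lemma \ref{geh}. We multiply by $|h|^{-n-\sigma_1}$ and integrate over small $h$. This proves Theorem \ref{T3} with $\sigma=\sigma_1/2$.\qed

\section{Gradient continuity and Theorem \ref{T1}}\label{S5}
We show that $u$ is regular near every Lebesgue point of $V(Du)$. After Lemma \ref{freeze}, this follows from the classical blow-up method \cite{Ev,AF2,CFM}. For a cube $Q\subset B_*$ of side $r$, put
\[
\Theta(x,t):=\frac{H(x,1+t)}{(1+t)^2}t^2,\qquad
E(Q):=\fint_Q\Theta\big(x,|Du-(Du)_Q|\big)dx,\qquad\Psi(Q):=E(Q)+r^{\kappa/2}.
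\]
The convex function $\Theta_p(t):=(1+t)^{p-2}t^2$ satisfies $\Theta_p\le\Theta(x,\cdot)$. Both are comparable to $t^2$ on bounded intervals.

\begin{lemma}[Excess decay]\label{exc}
For each $M\ge1$ there is $C^*_M$ with the following property. For each $\theta\in(0,1/8)$ there is $\eps>0$ such that, for all cubes $Q\subset B_*$,
\[
|(u)_Q|+|(Du)_Q|\le M\ \text{ and }\ \Psi(Q)\le\eps\quad\Longrightarrow\quad E(\theta Q)\le C^*_M\theta^2\Psi(Q).
\]
\end{lemma}

\begin{proof}
Fix $\theta$. Consider cubes $Q_k=Q(x_k,2R_k)$ that satisfy the first condition and have $\eps_k^2:=\Psi(Q_k)\to0$. It is enough to show that, along a subsequence, $\limsup\eps_k^{-2}E(\theta Q_k)\le C_M\theta^2$ with $C_M$ independent of $\theta$.

\emph{Step 1: rescaling.} By Lemma \ref{geh}, $\fint_{\frac12Q_k}\hh^{1+\delta}\le C_M$. We perform the truncation of Section 3 on $\frac12Q_k$, obtaining $v_k$, $g_k$ and $F_k=F(x_k,v_k(x_k),\cdot)$. By \eqref{gsmall},
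\begin{equation}\label{gk}
\fint_{\frac12Q_k}g_k\,dx\le C_M\eps_k^4 .
\end{equation}
In particular $v_k=u$ on at least half of $\frac12Q_k$ for large $k$. The oscillation of $v_k$ and the mean oscillation of $u$ on this cube tend to zero, so $|v_k(x_k)|\le M+1$ for large $k$. By \eqref{HH} and the definition of $g_k$, for $|A|\le M+1$ we have
\begin{equation}\label{comp}
\big|\Theta(x,|Du-A|)-\Theta(x_k,|Dv_k-A|)\big|\le C_Mg_k\qquad\text{a.e. in }\tfrac12Q_k.
\end{equation}
For such $A$, the function $\Phi_A$ is comparable to $\Theta(x_k,\cdot)$, with constants depending on $M$.

Let $A_k=(Du)_{Q_k}$. For $y\in Q(0,1)$ and $t\ge0$ put
\[
w_k(y):=\frac{v_k(x_k+R_ky)-(v_k)_{\frac12Q_k}-R_kA_ky}{\eps_kR_k},\qquad\Phi^k(t):=\eps_k^{-2}\Theta(x_k,\eps_kt).
\]
By \eqref{gk} and \eqref{comp}, $\int\Phi^k(|Dw_k|)\,dy\le C_M$. With $p_0=\min\{p,2\}$ we have $t^{p_0}\le c(1+\Phi^k(t))$. Hence, along a subsequence, $w_k\rightharpoonup w$ in $W^{1,p_0}$ and $(x_k,v_k(x_k),A_k)$ converges. Let $\mathcal A$ be the value of $\partial_{zz}F$ at the limit point. Then $|\mathcal A|\le C_M$, and by $\eqref{ass}_3$ it satisfies the Legendre--Hadamard condition with constant $1/C_M$.

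\emph{Step 2: linearization.} Define $G_k$ from $F_k$ and $A_k$ as in the proof of Lemma \ref{cacc}. By \eqref{G} and the continuity of $\partial_{zz}F$, for each $\eta>0$ there is a constant $C_\eta$, independent of $k$, such that for large $k$ and all $\zeta$
\begin{equation}\label{lin}
|\partial G_k(\zeta)-\mathcal A\zeta|\le\eta|\zeta|+C_\eta\Theta(x_k,|\zeta|).
\end{equation}
Let $\psi\in C_c^\infty(Q(0,1),\R^N)$. By \eqref{almost} and \eqref{gk}, for large $k$,
\[
\int_0^1\!\!\int\eps_k^{-1}\partial G_k\big(\eps_k(Dw_k+tD\psi)\big)\cdot D\psi\,dy\,dt\ge-C_M\eps_k^2 .
\]
The last term of \eqref{lin} contributes $O(\eps_k)$ to this integral. Letting $k\to\infty$ and then $\eta\to0$, we get $\int\mathcal A(Dw+\frac12D\psi)\cdot D\psi\,dy\ge0$. Replacing $\psi$ by its small multiples of both signs gives $\dv(\mathcal ADw)=0$. By the interior estimates for elliptic systems with constant coefficients, $w$ is smooth and $|D^2w|\le C_M\|Dw\|_{L^1}\le C_M$ on $Q(0,1/2)$.

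\emph{Step 3: return to $u$.} Let $Q'=Q(0,4\theta)$. Let $\ell_k$ and $\ell$ be the affine maps having the same mean and mean gradient on $Q'$ as $w_k$ and $w$, respectively. The maps $z_k=(w_k-\ell_k)-(w-\ell)$ have mean zero on $Q'$. Moreover $Dz_k\rightharpoonup0$, and $\int_{Q'}\Phi^k(|Dz_k|)$ is bounded. Note that $\Phi^k(t)\le Ct^2$ for $t\le1/\eps_k$.

Lemma \ref{two}, applied with a fixed but arbitrarily fine grid, therefore gives $\int_{Q'}\Phi^k(|z_k|/\theta)\,dy\to0$. Since $|w-\ell|\le C_M\theta^2$ on $Q'$, it follows that
\[
\limsup_k\fint_{Q'}\Phi^k\Big(\frac{|w_k-\ell_k|}\theta\Big)dy\le C_M\theta^2 .
\]
Put $A_k'=A_k+\eps_kD\ell_k$. Lemma \ref{cacc} on $2\theta Q_k$, together with \eqref{gk} and \eqref{comp}, yields
\[
\limsup_k\eps_k^{-2}\fint_{\theta Q_k}\Theta(x,|Du-A_k'|)\,dx\le C_M\theta^2 .
\]
Jensen's inequality for $\Theta_p$ gives $\limsup\eps_k^{-2}|(Du)_{\theta Q_k}-A_k'|^2\le C_M\theta^2$. So we may replace $A_k'$ by $(Du)_{\theta Q_k}$, which completes the proof.
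\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Given $M$, choose $\theta\in(0,1/8)$ with $C_M^*\theta^2+\theta^{\kappa/2}\le\theta^{\kappa/4}$, and take $\eps\le1$ in Lemma \ref{exc}. Under the hypotheses of that lemma, $\Psi(\theta Q)\le\theta^{\kappa/4}\Psi(Q)$. The inequalities of Jensen and Poincar\'e also give
\[
\fint_Q|Du-(Du)_Q|\,dx\le c\Psi(Q)^{1/2},\qquad
|(u)_{\theta Q}-(u)_Q|+|(Du)_{\theta Q}-(Du)_Q|\le C_{M,\theta}\Psi(Q)^{1/2}.
\]
By induction, there is $\eps_1>0$ such that the conditions
\begin{equation}\label{start}
|(u)_Q|+|(Du)_Q|<M/2,\qquad\Psi(Q)<\eps_1
\end{equation}
imply $\Psi(\theta^jQ)\le\theta^{j\kappa/4}\eps_1$ for all $j$. Conditions \eqref{start} persist under small translations of $Q$. By Campanato's theorem, $Du$ is then H\"older continuous near the center of $Q$, with exponent $\vartheta=\kappa/8$.

Now suppose that $x\in B_*$ and, for some matrix $A$,
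\begin{equation}\label{leb}
\lim_{r\to0}\fint_{Q(x,r)}|V(Du)-V(A)|^2dy=0 .
\end{equation}
Then $\fint_{Q(x,r)}|Du-A|^p\to0$. The means $(u)_{Q(x,r)}$ stay bounded, by Poincar\'e's inequality on dyadic scales. The means of $\hh^{1+\delta}$ stay bounded by Lemma \ref{geh}. Uniform integrability then gives $\Psi(Q(x,r))\to0$. Thus \eqref{start} holds for some $M$ and $r$, and $u$ is $C^{1,\vartheta}$ near $x$. Conversely, \eqref{leb} clearly holds outside $\Sing u$.

It remains to estimate the set where \eqref{leb} fails, which we do as in \cite{Mi}. Let $B'\Subset B_*$. By Theorem \ref{T3}, the measure
\[
\mathfrak m(S):=\int_{S\cap B'}\int_{B'}\frac{|V(Du(y))-V(Du(y'))|^2}{|y-y'|^{n+2\sigma}}\,dy'\,dy
\]
is finite. Fix $t>n-2\sigma$. By Vitali's covering lemma, $\mathfrak m(Q(x,r))=O(r^t)$ as $r\to0$ for $\mathcal H^t$-almost every $x\in B'$. At such a point, the mean square oscillation of $V(Du)$ on $Q(x,r)$ is $O(r^{t-n+2\sigma})$. Hence the means of $V(Du)$ converge, and \eqref{leb} holds because $V$ is onto. Therefore $\mathcal H^t(B'\cap\Sing u)=0$. Countably many such sets $B'$ cover $\Omega$.
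\end{proof}

\section{Large singular sets and Theorem \ref{T2}}
This section is independent of Sections 3--5, and its notation is local. Constants may depend on $n$, $N$, $d$ and on the objects being constructed. We take $N=90n+72$; for larger $N$ we append zero components to the maps below.

By a random matrix we always mean one taking finitely many values. We write $\Var\xi=\E|\xi-\E\xi|^2$, and $M(z)$ for the vector of all $2\times2$ minors of $z$.

\medskip
\emph{Step 1: the Cantor set and a vector field.} Define $\lambda\in(0,1/2)$ by $2^n\lambda^d=1$, and put $\mu:=(2\lambda)^n<1$. Let $Q=(-1,1)^n$. Let $S_1,\dots,S_{2^n}$ be the maps $y\mapsto\lambda y+\omega$ with $\omega\in\{-\frac12,\frac12\}^n$. For a word $w=i_1\dots i_k$ of length $|w|=k\ge0$, put $S_w=S_{i_1}\circ\dots\circ S_{i_k}$. Define
\[
G_k:=\bigcup_{|w|=k}S_w(Q),\qquad\Sigma:=\bigcap_k\overline G_k .
\]
The closed cubes of each generation are pairwise disjoint, and $\overline G_{k+1}\subset G_k$. The set $\Sigma$ is a self-similar Cantor set of dimension $d$. We shall use the nested shells
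\[
D_i:=G_{3-i}\setminus\overline G_{6+i}\quad(i=0,1,2,3),\qquad D_0\Subset D_1\Subset D_2\Subset D_3 .
\]
For $i=1,2,3$ we fix $\chi_i\in C_c^\infty(D_i,[0,1])$ with $\chi_i=1$ on $D_{i-1}$.

We claim that there is $X\in C_c^\infty(D_0,\R^n)$ such that
\begin{equation}\label{div}
\sum_w(\dv X)(S_w^{-1}x)=1-\mu>0\qquad\text{for }x\in G_5\setminus\Sigma,
\end{equation}
where the sum runs over all words. Take $\psi\in C_c^\infty(Q)$ with $\psi=1$ near $\overline G_1$. Put $\psi_k=\sum_{|w|=k}\psi\circ S_w^{-1}$ and $\rho_k=\psi_k-\psi_{k+1}$. The function $\rho_1-\mu\rho_0$ has integral zero and compact support in $Q\setminus\overline G_3$. This open set is connected, because $n\ge2$. Hence $\rho_1-\mu\rho_0=\dv Y$ for some $Y\in C_c^\infty(Q\setminus\overline G_3,\R^n)$.

Let $X=\lambda^3\sum_{|w|=3}Y\circ S_w^{-1}$. Then $\dv X=\rho_4-\mu\rho_3$. Outside $\Sigma$, the sum in \eqref{div} telescopes to $\psi_4-\mu\psi_3$, which equals $1-\mu$ on $G_5$. This proves the claim.

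\medskip
\emph{Step 2: the map.} Let $h(y)=\sum_{l=2}^n(y_1^3-3y_1y_l^2)$, a harmonic polynomial, and let $B=\operatorname{diag}(1,-1,0,\dots,0)$. The linear map
\[
\Lambda(y,t):=(D^2h(y),tB),\qquad(y,t)\in\R^n\times\R,
\]
is injective. Its values lie in the space $\mathcal S$ of pairs of symmetric trace-free matrices.

Let $R\ge1$ be a frequency, to be fixed in Step 3, and let $\mathcal K=\{0,e_1,e_2,e_1+e_2\}$. We define a smooth map $f(y,t)$ with values in $\R^{10n+8}$ by listing its components. Each complex component counts as two real ones.
\begin{equation}\label{block}
\begin{aligned}
&\chi_3(y)Dh(y)\quad\text{and}\quad t\chi_3(y)By,\\
&g_{i,l}(y):=\chi_i(y)\frac{e^{\ii Ry_l}}{\ii R}&&(i,l\in\{1,2\}),\\
&\phi_{m,k}(y):=X_m(y)e^{\ii Rk\cdot y}&&(1\le m\le n,\ k\in\mathcal K).
\end{aligned}
\end{equation}
Each $f(\cdot,t)$ has compact support in $D_3$. We call the first $2n$ rows of $D_yf$ its \emph{core}. The core does not depend on $R$, and it equals $\Lambda(y,t)$ when $y\in D_2$.

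The parameter $t$ will record the address of a cube. Choose increasing affine maps $\sigma_1,\dots,\sigma_{2^n}$ that send $[0,1]$ onto pairwise disjoint closed subintervals of $(0,1)$. For $w=i_1\dots i_k$, put $\sigma_w=\sigma_{i_k}\circ\dots\circ\sigma_{i_1}$; note the reversed order. For $j\in\mathbb Z/9\mathbb Z$ define
\[
u_j(x,t):=\sum_{|w|\equiv j\ (\mathrm{mod}\ 9)}\lambda^{|w|}f\big(S_w^{-1}x,\sigma_w(t)\big),\qquad U_j:=D_xu_j,\qquad U:=(U_j)_j\in\R^{N\times n}.
\]
For fixed $j$, the sets $S_w(D_3)=S_w(Q)\setminus\overline G_{|w|+9}$ in this sum are pairwise disjoint. Hence $u_j(\cdot,t)$ is Lipschitz, and $U$ is smooth on $(\R^n\setminus\Sigma)\times\R$.

Let $x\in\overline G_9\setminus\Sigma$ and let $v$ be a word. The point $S_vx$ can belong to $S_w(D_3)$ only if $w=vw'$ for some word $w'$. Since $\sigma_{vw'}=\sigma_{w'}\circ\sigma_v$, we obtain
\begin{equation}\label{self}
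U_{j+|v|}(S_vx,t)=U_j(x,\sigma_v(t)).
\end{equation}
For $k\ge9$ put $K_k:=U\big((\overline G_k\setminus\Sigma)\times[0,1]\big)$. Repeated use of \eqref{self} with $|v|=9$ shows that $K_k=U\big((\overline G_k\setminus G_{k+9})\times[0,1]\big)$. So $K_k$ is compact. We set $\widetilde K:=K_{18}$ and $K:=K_{28}$. One more use of \eqref{self} gives
\begin{equation}\label{inner}
K\subset U\big((G_{18}\setminus\Sigma)\times(0,1)\big)\subset\widetilde K .
\end{equation}

Next we show that a single core determines the whole gradient. The intervals $\sigma_v([0,1])$ with $|v|=9$ are pairwise disjoint. For $y\in\overline D_2$ and $t$ in the interval $\sigma_v([0,1])$, define
\[
\Gamma_j(y,t):=\big(U_{i-j}(S_vy,\sigma_v^{-1}(t))\big)_{i\in\mathbb Z/9\mathbb Z}.
\]
This map extends smoothly to a neighborhood of its compact domain, so it is Lipschitz. We claim that
\begin{equation}\label{det}
U(S_wy,t)=\Gamma_j(y,\sigma_w(t))\qquad\text{if }y\in D_2,\ S_wy\in\overline G_{18},\ |w|\equiv j,\ t\in[0,1].
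\end{equation}
Indeed, $S_wy\notin\overline G_{|w|+8}$ forces $|w|>9$. So we can write $w=w'v$ with $|v|=9$, and apply \eqref{self} to the word $w'$ and the point $S_vy$.

\medskip
\emph{Step 3: the minors control the variance.} The following estimate is the main point of the construction.

\begin{proposition}\label{rig}
If $R$ is large enough, there is $C$ such that every random matrix $\xi$ with values in $\widetilde K$ satisfies
\[
\Var\xi\le C\,\big|\E M(\xi-\E\xi)\big| .
\]
\end{proposition}

\begin{proof}
Put $\Delta=|\E M(\xi-\E\xi)|$. Since $\widetilde K$ is bounded, we may assume that $\Delta$ is smaller than any given positive constant.

Write $\xi=U(x,t_0)$ with random $x\in\overline G_{18}\setminus\Sigma$ and $t_0\in[0,1]$. For each $j$ we define a random point $(y^j,t^j)$. If $x\in S_w(D_3)$ for some $w$ with $|w|\equiv j$, it is $(S_w^{-1}x,\sigma_w(t_0))$. Otherwise $y^j$ is a fixed point outside $\overline Q$, and $t^j=0$. In both cases the $j$-th block of $\xi$ is $D_yf(y^j,t^j)$.

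By \eqref{div}, $\sum_j\dv X(y^j)=1-\mu$. So there are indices $j$ and $m$ with
\begin{equation}\label{mean}
|\E DX_m(y^j)|\ge\frac{1-\mu}{9n}.
\end{equation}
We fix them and write $(y,t)=(y^j,t^j)$. We first prove that
\begin{equation}\label{conc}
\E\big(1-\chi_i(y)\big)\le\frac3R\,\E|D\chi_i(y)|+C\Delta\qquad(i=1,2).
\end{equation}

Let $A_k=\E D\phi_{m,k}(y)\in\mathbb C^n$, and choose $k\in\mathcal K$ for which $|A_k|$ is largest. By \eqref{mean}, $|A_k|\ge(1-\mu)/(9n)$. Choose $l\in\{1,2\}$ with $|A_k\wedge e_l|\ge|A_k|/\sqrt2$. Choose the sign so that $k'=k\pm e_l\in\mathcal K$, and put $g=g_{i,l}$ for the plus sign and $g=\overline{g_{i,l}}$ for the minus sign.

On $D_0$, which contains the support of $X$, we have $Dg=e^{\pm\ii Ry_l}e_l$. Hence, at every point of $\R^n$,
\[
D\phi_{m,k}\wedge Dg=D\phi_{m,k'}\wedge e_l,\qquad D\phi_{m,k'}\wedge D\bar g=D\phi_{m,k}\wedge e_l .
\]
Evaluated at $y$, the left-hand sides are linear combinations of $2\times2$ minors of $\xi$. Since $\E M(\xi-\E\xi)=\E M(\xi)-M(\E\xi)$, taking expectations gives
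\[
|A_{k'}\wedge e_l-A_k\wedge\E Dg|+|A_k\wedge e_l-A_{k'}\wedge\E D\bar g|\le C\Delta .
\]
The vector $\E Dg$ is within distance $\eps:=R^{-1}\E|D\chi_i|$ of $\omega e_l$, where $\omega=\E(\chi_ie^{\pm\ii Ry_l})$ and $|\omega|\le\E\chi_i\le1$. Using $|A_{k'}|\le|A_k|$, we find
\begin{align*}
|A_{k'}\wedge e_l|&\le|A_k\wedge e_l|+\eps|A_k|+C\Delta,\\
|A_k\wedge e_l|&\le(\E\chi_i)\,|A_{k'}\wedge e_l|+\eps|A_k|+C\Delta .
\end{align*}
Thus $(1-\E\chi_i)|A_k\wedge e_l|\le2\eps|A_k|+C\Delta$. Dividing by $|A_k\wedge e_l|$ proves \eqref{conc}.

Now put $\delta_1=\Prob(y\in D_2\setminus D_1)$ and $\delta_2=\Prob(y\notin D_2)$. The constants $C_1,C_2,C_3$ below do not depend on $R$. If $R\ge12\|D\chi_1\|_\infty$ and $\Delta$ is small, then \eqref{conc} gives
\begin{equation}\label{d2}
\Prob(y\in\supp\chi_1)\ge\frac12,\qquad\delta_2\le\frac{C_1}R\,\delta_1+C\Delta .
\end{equation}

Let $\zeta$ be the core of the $j$-th block. Every $n\times n$ matrix $Z$ satisfies
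\[
|Z|^2=\big[\tr(Z^2)-(\tr Z)^2\big]+\tfrac12|Z-Z^T|^2+(\tr Z)^2,
\]
and the bracket is a linear combination of $2\times2$ minors. We apply this to both halves of $\zeta-\E\zeta$. The core is bounded independently of $R$, and it belongs to $\mathcal S$ when $y\in D_2$. Therefore
\begin{equation}\label{core}
\Var\zeta\le C\Delta+(n+2)\,\E\dist^2(\zeta,\mathcal S)\le C\Delta+C_2\delta_2 .
\end{equation}

On the other hand, $\Var\zeta=\frac12\E|\zeta-\zeta'|^2$, where $\zeta'$ is an independent copy of $\zeta$. The sets $\supp\chi_1$ and $D_2\setminus D_1$ are a positive distance apart, and $\zeta=\Lambda(y,t)$ on both. Since $\Lambda$ is injective, the first part of \eqref{d2} gives $\delta_1\le C_3\Var\zeta$. Combining the three estimates, we obtain
\[
\delta_2\le\frac{C_1C_2C_3}R\,\delta_2+C\Delta .
\]
We fix $R\ge\max\{1,\,12\|D\chi_1\|_\infty,\,2C_1C_2C_3\}$. Then $\delta_2\le C\Delta$, and $\Var\zeta\le C\Delta$ by \eqref{core}.

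Finally, by \eqref{det}, $\xi$ is a Lipschitz function of $\zeta$ on the event $\{y\in D_2\}$. Using an independent copy again, we conclude that $\Var\xi\le C\Var\zeta+C\delta_2\le C\Delta$.
\end{proof}

\emph{Step 4: smooth equations for $K$.} We construct a smooth vector-valued map $P$ on $\R^{N\times n}$, affine outside a compact set, such that
\begin{equation}\label{P}
P=0\ \text{ on }K,\qquad\dist(z,\widetilde K)\le C|P(z)|\ \text{ for all }z .
\end{equation}
Let $\pi_j\colon\R^{N\times n}\to\R^n\times\R$ be the linear map that applies a fixed left inverse of $\Lambda$ to the first $2n$ rows of the $j$-th block.

Let $A\in K$. By \eqref{inner} and \eqref{div}, we can write $A=U(S_wy_0,t_0)$ with $y_0\in D_0$, $S_wy_0\in G_{18}$ and $t_0\in(0,1)$. Let $j\equiv|w|$. For $(y,t)$ near $\pi_jA=(y_0,\sigma_w(t_0))$, formula \eqref{det} shows that $\Gamma_j(y,t)=U(S_wy,\sigma_w^{-1}(t))$. So near $\pi_jA$ the map $\Gamma_j$ is defined, smooth and takes values in $\widetilde K$. Hence
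\[
P_A(z):=z-\Gamma_j(\pi_jz)
\]
is smooth near $A$, and there $|P_A(z)|\ge\dist(z,\widetilde K)$.

The rows of the $j$-th block that correspond to $g_{1,1}$ do not all vanish at $A$, and so they do not all vanish near $A$. If $z=U(x,t)\in\widetilde K$ is near $A$, it follows that $x\in S_{w'}(D_1)$ for some $w'$ with $|w'|\equiv j$. Then \eqref{det} gives $z=\Gamma_j(\pi_jz)$, that is, $P_A(z)=0$.

We cover $K$ by finitely many such bounded neighborhoods, with maps $P_1,\dots,P_r$. Take a smooth partition of unity $\theta_0,\dots,\theta_r$ on $\R^{N\times n}$, where $\theta_0=0$ near $K$ and $\theta_1,\dots,\theta_r$ have compact support in the respective neighborhoods. Then
\[
P(z):=\big(\theta_0(z),\ \theta_0(z)z,\ \theta_1(z)P_1(z),\dots,\theta_r(z)P_r(z)\big)
\]
has the required properties.

Let $\mathcal Z$ be the class of random matrices $\zeta$ with $\E\zeta=0$ and $\E M(\zeta)=0$. We write $\|\zeta\|^2=\E|\zeta|^2$. Given $z$ and $\zeta\in\mathcal Z$, decompose $z+\zeta=\xi+e$, where $\xi\in\widetilde K$ and $|e|=\dist(z+\zeta,\widetilde K)$. Then $\xi-\E\xi=\zeta-(e-\E e)$, and Proposition \ref{rig} gives
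\[
\|\zeta\|^2\le2\Var\xi+2\|e\|^2\le C\|\zeta\|\|e\|+C\|e\|^2 .
\]
Thus $\|\zeta\|\le C\|e\|$. After multiplying $P$ by a constant, we obtain from \eqref{P} that
\begin{equation}\label{coer}
\|P(z+\zeta)\|\ge2\|\zeta\|\qquad\text{for all }z\in\R^{N\times n},\ \zeta\in\mathcal Z .
\end{equation}

\medskip
\emph{Step 5: the integrand.} The function $W:=|P|^2$ is smooth and has bounded second derivatives. For large $|z|$ it is a positive multiple of $1+|z|^2$. Define
\[
F_0(z):=\inf_{\zeta\in\mathcal Z}\E\big[W(z+\zeta)-|\zeta|^2\big].
\]
By \eqref{coer}, each of these expectations is at least $\frac34\E W(z+\zeta)$. Hence $0\le F_0\le W$ and $F_0(z)\ge|z|^2/C-C$. As an infimum of uniformly semiconcave functions, $F_0$ is semiconcave.

The function $F_1:=F_0-|\cdot|^2$ is given by $F_1(z)=\inf_{\zeta\in\mathcal Z}\E(W-|\cdot|^2)(z+\zeta)$. Suppose that $\zeta\in\mathcal Z$, and that $\zeta'$ belongs to $\mathcal Z$ conditionally on each value of $\zeta$. Then $\zeta+\zeta'\in\mathcal Z$, because $M$ is quadratic. It follows that
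\begin{equation}\label{pc}
F_1(z)\le\E F_1(z+\zeta)\qquad\text{for all }z\in\R^{N\times n},\ \zeta\in\mathcal Z .
\end{equation}
By the characterization recalled in Section 2, property \eqref{pc} implies polyconvexity. It is preserved by mollification.

We claim that $F_0=W$ near $K$. Let $A\in K$, $\varrho=|z-A|$ and $\zeta\in\mathcal Z$. Since $P(A)=0$, and $DP$ and $D^2P$ are bounded,
\[
|P(z)|\le C\varrho,\qquad|\E P(z+\zeta)-P(z)|\le C\|\zeta\|^2,\qquad|P(z+\zeta)-P(z)-P(A+\zeta)|\le C\varrho|\zeta| .
\]
Using \eqref{coer} at $A$, we obtain for small $\varrho$, uniformly in $A$ and $\zeta$,
\begin{align*}
\E W(z+\zeta)-W(z)&=\|P(z+\zeta)-P(z)\|^2+2P(z)\cdot\big(\E P(z+\zeta)-P(z)\big)\\
&\ge\big[(2-C\varrho)^2-C\varrho\big]\|\zeta\|^2\ge\|\zeta\|^2 .
\end{align*}
This proves the claim. In particular, $F_0$ is smooth in an open neighborhood $\mathcal O$ of $K$.

Let $F_\eps$ be a standard mollification of $F_0$. Then $F_\eps-|\cdot|^2$ differs from the mollification of $F_1$ by a constant, so it is polyconvex. By semiconcavity, $\partial_{zz}F_\eps\le C\,\mathrm{Id}$. By separate convexity, the diagonal entries of $\partial_{zz}F_\eps$ are nonnegative. These two facts bound $\partial_{zz}F_\eps$; compare \cite{BKK}.

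Take $\theta\in C_c^\infty(\mathcal O,[0,1])$ with $\theta=1$ on $K$, and set
\[
F:=1+\theta F_0+(1-\theta)F_\eps=1+F_\eps+\theta(F_0-F_\eps).
\]
Then $F$ is smooth with bounded second derivatives, and $F\approx1+|z|^2$. Moreover $F\ge1$, with equality on $K$. As $\eps\to0$, $\theta(F_0-F_\eps)$ tends to zero in $C^2$. For small $\eps$, the function $\frac12|z|^2+\theta(F_0-F_\eps)$ is therefore convex, and so $F-\frac12|z|^2$ is polyconvex. This proves (i).

\medskip
\emph{Step 6: conclusion.} Fix a word $v$ of length $28$ and put
\[
u(x):=\lambda^{-28}\big(u_j(S_vx,0)\big)_j,\qquad x\in Q .
\]
This map is Lipschitz. Outside the null set $\Sigma$ it is smooth and satisfies $Du\in K$. This proves (ii).

Every neighborhood of a point of $\Sigma$ contains a cube $S_w(Q)$ with $|w|\equiv0$. Consider the complex row of $U_0$ that corresponds to $g_{1,1}$. It has modulus one on $S_w(D_0)$, and it vanishes on the open set $S_w(D_2\setminus\overline D_1)$. So $U_0(\cdot,0)$ has no continuous representative near any point of $\Sigma$. Since $S_v(\Sigma)\subset\Sigma$, we get $\Sing u=\Sigma$, which proves (iii).

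For the last assertion, choose a smooth nondecreasing function $\eta\colon[0,\infty)\to[0,1]$ that vanishes on $[0,1+\max_K|z|]$ and equals one near infinity. For $e\ge2$ put
\[
F^{(e)}(z):=F(z)+\int_0^{|z|}\eta(t)t^{e-1}dt .
\]
This function is minimal on $K$. It is the sum of the polyconvex function $F-\frac12|z|^2$ and a convex function whose Hessian is comparable to $(1+|z|)^{e-2}\mathrm{Id}$. By \eqref{elem}, the integrand $F^{(p)}(z)+a(x)F^{(q)}(z)+b(x)F^{(s)}(z)$ satisfies \eqref{ass}. For almost every $x$ it attains its minimum at $z=Du(x)$, so $u$ is a minimizer. The proof of Theorem \ref{T2} is complete.\qed

\end{document}
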